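\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Energy transfer and failure of asymptotic completeness for the nonlinear Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that generic solutions of the defocusing Klein-Gordon equation on $\R^d$ with power $1<p<1+4/(d+1)$ are unbounded in $H^s\times H^{s-1}$, for any $s>1$. Hence neither scattering nor modified scattering holds in these spaces, even for small data. The range contains every power below the cubic one if $d=1$, and the critical power together with an interval of short range powers if $d\geq2$. We construct smooth data for which almost all the energy moves to an arbitrarily high harmonic. In null coordinates the construction reduces to a control problem for an ODE.
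\end{abstract}

\section{Introduction}
We consider the completeness problem for the defocusing Klein-Gordon equation in $d\geq 1$ space dimensions:
\begin{equation}\label{kg}
\square v+v=-f(v),\qquad f(v)=|v|^{p-1}v,
\end{equation}
where $\square=\pa_t^2-\triangle$ and $v$ is real. We write $v[t]=(v(t),\pa_tv(t))$, and denote the norm and inner product of $\cH^s=H^s\times H^{s-1}$ by $\|\cdot\|_s$ and $\langle\cdot,\cdot\rangle_s$. For energy subcritical $p$, data in $\cH^1$ give a unique global solution, and the energy
$$
E(v)=\tfrac12\|v[t]\|_1^2+\int F(v)\,dx,\qquad F(v)=\frac{|v|^{p+1}}{p+1},
$$
is conserved \cite{GV}.

Since free waves decay like $t^{-d/2}$, the nonlinearity is of long range if $p\leq1+2/d$ and of short range otherwise. In the critical case $d=1$, $p=3$, Delort \cite{D} and Lindblad and Soffer \cite{LS} proved that small, smooth, compactly supported data lead to a free wave with a corrected phase,
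$$
v\sim\varrho^{-1/2}\re\big(a\,e^{i\varrho+\frac{3i}8|a|^2\ln\varrho}\big),\qquad a=a(x/\varrho),\quad\varrho=(t^2-x^2)^{1/2}.
$$
In \cite{LS} this is derived from an ODE along rays, and two directions are pointed out: other dimensions and nonlinearities, and larger spaces of data.

Above the power $1+4/d$ no decay of the data is needed. All finite energy solutions scatter there in the energy subcritical range, see Nakanishi \cite{N} and the references in it, and \cite{KSV} for the endpoint when $d=2$. Below $1+4/d$ the completeness results that we know of are for small data in weighted Sobolev spaces. They cover the short range powers near $1+2/d$ for $d\leq3$, by work of Hayashi and Naumkin \cite{HN1,HN2} and recently of Sasaki \cite{Sa}. It is natural to ask whether the weights are only a tool, so that solutions with data in $\cH^s$ still scatter in $\cH^s$, perhaps after a correction of the phase. We show that the answer is no for every $s>1$ if
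\begin{equation}\label{range}
1<p<1+\frac4{d+1}.
\end{equation}
For $d=1$ this is $p<3$. For $d\geq2$ it includes the critical power, and the short range powers $2<p<7/3$ in the plane and $5/3<p<2$ in space.

\begin{theorem}\label{main}
Suppose that \eqref{range} holds and that $s>1$. There is a dense $G_\delta$ subset of $\cH^s$ such that every solution of \eqref{kg} with data in this set satisfies
$$
\limsup_{t\to\infty}\|v[t]\|_s=\infty.
$$
\end{theorem}

The free flow preserves the $\cH^s$ norm, and so does any correction of the phase of the Fourier transform. Hence these solutions, among which are arbitrarily small ones, have neither free nor modified asymptotics in $\cH^s$. For $1<s\leq3/2$ the norm is finite at all times, see Lemma \ref{cauchy}; for larger $s$ we allow it the value $\infty$. The growth comes from an almost complete transfer of energy. Let $\Pi_{\leq N}$ and $\Pi_{>N}$ be the projections on the frequencies $|\xi|\leq N$ and $|\xi|>N$.

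\begin{theorem}\label{transfer}
Suppose that \eqref{range} holds, and let $\Lambda>1$ and $0<\eps<1$. There is an $N>1$ such that for any $s>1$ and $\lambda>0$ there are a solution of \eqref{kg} with $C_0^\infty$ data and a time $t_*>\Lambda$ for which $\lambda<\|v[0]\|_1<2\lambda$ and
\begin{gather}
\|v[0]\|_s<N^{s-1}\|v[0]\|_1,\qquad 2E(v)<(1+\eps)\|v[0]\|_1^2,\label{t1}\\
\|\Pi_{\leq N}v[0]\|_1>(1-\eps)\|v[0]\|_1,\qquad
\|\Pi_{>\Lambda N}v[t_*]\|_1>(1-\eps)\|v[0]\|_1.\label{t2}
\end{gather}
\end{theorem}

Growth of Sobolev norms has mostly been found where dispersion is obstructed. For the cubic Schr\"odinger equation, large growth on $\T^2$ is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Unbounded orbits were obtained on $\R\times\T^d$ by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV}, and on $\T^2$ in a recent preprint of Chen \cite{C}. On $\R^d$ there is growth for the logarithmic Schr\"odinger equation, whose nonlinearity is not small at small amplitudes \cite{CG}. We know of no earlier unbounded orbit for \eqref{kg} in the energy subcritical range.

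\begin{remark}
Theorem \ref{main} does not decide completeness in the energy space $\cH^1$, nor the behavior of a fixed solution with compactly supported data. The supports in Theorem \ref{transfer} grow with $\Lambda$, so there is no conflict with the weighted theory. We do not know whether \eqref{range} is sharp. The coupling constant \eqref{gamma} on which the proof rests vanishes for the cubic equation.
\end{remark}

For the proof we write $x=(x_1,x')$ and use four plane waves along the $x_1$ axis. In null coordinates their phases are
$$
\varphi_j=\tfrac12P_j(t-x_1)+\tfrac12P_j^{-1}(t+x_1)=\omega_jt-k_jx_1,\qquad P_j>0,\quad \omega_j^2=1+k_j^2 .
$$
We arrange that $\varphi_2=n\varphi_1+\varphi_3-\varphi_4$, where $n$ is a large odd integer, $P_1=N$ is much larger still, and $P_3$, $P_4$ are close to $1$. A wave of amplitude $\delta$ feels the nonlinearity after a time $1/\mu$, $\mu=\delta^{p-1}$, so we put
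\begin{equation}\label{slow}
\tau=\mu t,\qquad\zeta=\mu(t-x_1),\qquad Y=x'/\ell,\qquad \ell=\mu^{-\gamma}.
\end{equation}
Diffraction is negligible if $\gamma>1/2$. The $L^2$ norm of such a wave is of size
\begin{equation}\label{A}
A=\delta\,(\mu^{-1}\ell^{d-1})^{1/2}.
\end{equation}
Condition \eqref{range} says exactly that we can fix $\gamma>1/2$ so that $A\to0$ as $\delta\to0$. This is the geometry of Knapp's example in restriction theory. If $d=1$ the variables $x'$ and $Y$ are absent.

Substituting $v=\delta\sum2\re(a_j(\tau,\zeta,Y)e^{i\varphi_j})$ in \eqref{kg} and keeping the resonant terms gives
\begin{equation}\label{res}
2i(\omega_j\pa_\tau+P_j^{-1}\pa_\zeta)a_j+g_j(a)=0,\qquad j=1,\dots,4,
\end{equation}
with $g_j$ defined in \eqref{g} below. We confine the waves $1$ and $2$ to a thin strip along a null line. The waves $3$ and $4$ cross the strip so quickly that they are hardly changed, and their amplitudes $c=(a_3,a_4)$ can be prescribed. In the variable $\sigma=\tau/N$ we are left with the ODE
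\begin{equation}\label{ode}
i\dot z_1+g_1(z,c(\sigma))=0,\qquad in\dot z_2+g_2(z,c(\sigma))=0,\qquad z=(z_1,z_2),
\end{equation}
in which $c$ is a control. We choose it so that $z_1$ is emptied into $z_2$. The parameters are fixed in the order $n$, $c$, $N$, $\delta$.

The passage to \eqref{res} is weakly nonlinear geometric optics, c.f.\ \cite{JMR}; Carles and Faou \cite{CF} used it to produce energy cascades on the torus. Matching the phase of a high harmonic by means of an auxiliary wave is an idea from nonlinear optics \cite{ABDP,Co}. Baire's theorem was used to pass from finite growth to unbounded orbits by Hani \cite{Ha} and by G\'erard and Grellier \cite{GG}.

\section{The phase matching}
Fix an odd integer $n\geq3$ and let $P_1=N$, $P_3=1$. The relation $\varphi_2=n\varphi_1+\varphi_3-\varphi_4$ means that
$$
P_2+P_4=nN+1,\qquad P_2^{-1}+P_4^{-1}=nN^{-1}+1.
$$
With $h=1/N$, elimination of $P_2$ gives $P_4^{-1}=1+nh-h/(n+h(1-P_4))$. By the implicit function theorem this has a solution which is analytic near $h=0$, and
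\begin{equation}\label{P}
P_4=1-(n-n^{-1})h+O(h^2),\qquad P_2=nN+(n-n^{-1})h+O(h^2).
\end{equation}
Hence for large $N$ we have $0=k_3<|k_4|<k_1<k_2$, $\omega_3=1$ and $\omega_4\leq2$, while $\omega_1,k_1=N/2+O(h)$ and $\omega_2,k_2=nN/2+O(h)$.

Let $\theta=(\theta_1,\theta_3,\theta_4)\in\T^3$, $\theta_2=n\theta_1+\theta_3-\theta_4$ and $\varphi=(\varphi_1,\varphi_3,\varphi_4)$. For $m=(m_1,m_3,m_4)\in\mathbb Z^3$ we have $(\square+1)e^{im\cdot\varphi}=D_me^{im\cdot\varphi}$, where
$$
D_m=1-(m_1N+m_3+m_4P_4)(m_1N^{-1}+m_3+m_4P_4^{-1}).
$$

\begin{lemma}\label{match}
For all large $N$ outside a countable set, $D_m=0$ only if $m\cdot\theta$ is one of the eight linear forms $\pm\theta_j$.
\end{lemma}
\begin{proof}
Since $hD_m$ is analytic in $h$, it suffices to find the $m$ for which $D_m$ vanishes identically. If $m_1\neq0$, the first factor in $D_m$ tends to infinity with $N$. The second must then tend to $0$, so $m_4=-m_3$ and $m\cdot\theta=(m_1-nm_3)\theta_1+m_3\theta_2$. If $m_1=0$, then $m\cdot\theta=m_3\theta_3+m_4\theta_4$. In both cases $m\cdot\theta=\alpha\theta_j+\beta\theta_l$ with integers $\alpha,\beta$, where $P_j/P_l$ is not constant by \eqref{P}. Since
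$$
1-D_m=\alpha^2+\beta^2+\alpha\beta\,(P_j/P_l+P_l/P_j),
$$
we get $\alpha\beta=0$ and $\alpha^2+\beta^2=1$.
\end{proof}

From now on $N$ is as in the lemma. Let $\langle\cdot\rangle$ be the mean over $\theta$, and set, for $a\in\C^4$,
\begin{equation}\label{g}
\begin{gathered}
W(a,\theta)=\sum_{j=1}^42\re(a_je^{i\theta_j}),\qquad H(a)=\langle F(W)\rangle,\\
g_j(a)=\langle f(W)e^{-i\theta_j}\rangle=\frac{\pa H}{\pa\bar a_j}.
\end{gathered}
\end{equation}
The $g_j$ are locally Lipschitz and do not depend on $N$. Translating $\theta$ shows that $H$ is invariant under $a_j\mapsto e^{i\theta_j}a_j$, for any $\theta\in\T^3$. Differentiating this in $\theta_1$ gives
\begin{equation}\label{sym}
\im(\bar a_1g_1)+n\im(\bar a_2g_2)=0.
\end{equation}
If $a_1=a_2=0$ then $W$ does not depend on $\theta_1$, and $H$ depends only on $|a_3|$ and $|a_4|$. Hence
\begin{equation}\label{aux}
g_1=g_2=0,\qquad g_j=\Omega_j(|a_3|,|a_4|)\,a_j,\quad j=3,4,\qquad\text{when }a_1=a_2=0.
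\end{equation}
Here $\Omega_j$ is real and continuous where $a_j\neq0$. It is locally bounded, because $g_j$ is Lipschitz and vanishes with $a_j$.

\section{The control of the ODE}
The function $f$ is not smooth. We take the third wave to be much larger than the others, so that the average over its phase smooths $f$.

\begin{lemma}\label{couple}
Let $1<p<3$, let $b>0$ be small, and let $c=\frac12(1,be^{i\psi})$ with $\psi\in\R$. There are a real polynomial $Q$ and a number $\kappa\neq0$, both independent of $\psi$, such that as $z\to0$
\begin{equation}\label{taylor}
g_2(z,c)=Q(|z_1|^2,|z_2|^2)\,z_2+\kappa e^{-i\psi}z_1^n+O(|z|^{n+1}).
\end{equation}
\end{lemma}
\begin{proof}
We have $W=\cos\theta_3+b\cos(\theta_4+\psi)+2\re(z_1e^{i\theta_1}+z_2e^{i\theta_2})$. Translating $\theta_4$ shows that $H$ depends on $\psi$ only through $e^{i\psi}z_2$, so we may take $\psi=0$.

We claim that $H$ is $C^\infty$ in $(b,z)$ near $0$. Split the $\theta_3$ integral by a partition of unity. Where $|\cos\theta_3|\geq1/4$, $W$ stays away from the singularity of $F$. Where $|\cos\theta_3|\leq1/2$ we have $\pa W/\pa\theta_3\neq0$ and can take $W$ as the variable of integration. This gives the integral of $F(W)$ against a compactly supported density which is smooth in all variables, and the claim follows.

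Since $H$ is invariant under $z\mapsto(e^{i\phi}z_1,e^{in\phi}z_2)$, its Taylor polynomial of degree $n+1$ in $z$ is a real polynomial in $|z_1|^2,|z_2|^2$ plus $2\re(\kappa z_1^n\bar z_2)$. This proves \eqref{taylor}. To find $\kappa$, let
$$
G(u)=\frac1{2\pi}\int_0^{2\pi}f(\cos\phi+u)\cos\phi\,d\phi,
$$
which is smooth near $u=0$ by the same argument. When $z_2=0$, integration in $\theta_3$ gives
$$
g_2=\big\langle G\big(b\cos\theta_4+2\re(z_1e^{i\theta_1})\big)e^{-in\theta_1+i\theta_4}\big\rangle,
$$
and hence
$$
\kappa=\frac1{n!}\big\langle G^{(n)}(b\cos\theta_4)\cos\theta_4\big\rangle=\frac{b}{2\,n!}\,G^{(n+1)}(0)+O(b^2).
$$
If $p>n+1$ we can differentiate under the integral sign. Using that $n$ is odd and that the mean of $|\cos\phi|^q$ is $2^{-q}\Gamma(q+1)/\Gamma(q/2+1)^2$, we get
\begin{equation}\label{gamma}
G^{(n+1)}(0)=\frac{\Gamma(p+1)}{\Gamma(p-n)}\,\big\langle|\cos\theta_3|^{p-n}\big\rangle
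=\frac{2^{n+1-p}\,\Gamma(p+1)}{\Gamma(\frac{p-n}2)\,\Gamma(\frac{p-n}2+1)}.
\end{equation}
The change of variables above shows that the left side is holomorphic in $p$ for $\re p>0$. It therefore equals the right side for all $p>0$, and this is not zero unless $p$ is an odd integer.
\end{proof}

By \eqref{sym}, the quantity $|z_1|^2+n^2|z_2|^2$ is constant along solutions of \eqref{ode}, whatever the control. In particular they exist for all $\sigma$.

\begin{lemma}\label{steer}
Let $0<\eps<1$. There are $\rho>0$, $S>0$ and $c\in C_0^\infty((0,S);\C^2)$ such that the solution of \eqref{ode} with $z(0)=(\rho,0)$ satisfies $n|z_2(S)|>(1-\eps)\rho$.
\end{lemma}
\begin{proof}
Fix $b$ as in Lemma \ref{couple} and use the controls $\frac12(1,be^{i\psi})$ with $\psi$ piecewise constant. Let $K$ be the closure of the set of points that can be reached from $(\rho,0)$. It is compact, and it is invariant under the forward flow for each constant $\psi$. Let $z\in K$ be a point where $|z_2|$ is maximal, and suppose that $n|z_2|\leq(1-\eps)\rho$. Then $|z_1|\geq\eps^{1/2}\rho$. If $z_2\neq0$, we can by \eqref{taylor} choose $\psi$ so that at this point
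$$
n\frac{d}{d\sigma}|z_2|=-\frac{\im(\bar z_2g_2)}{|z_2|}\geq|\kappa|\eps^{n/2}\rho^n-C\rho^{n+1}.
$$
If $z_2=0$, the same lower bound holds for $n|\dot z_2|$. For small $\rho$ it is positive, which contradicts the maximality. Hence some reachable point has $n|z_2|>(1-\eps)\rho$. Finally, $z(S)$ depends continuously on the control in $L^1$, as long as the control stays bounded, so we can replace the control by one in $C_0^\infty((0,S))$.
\end{proof}

\section{The resonant system}
With $\rho$, $S$, $c$ as in Lemma \ref{steer}, let
$$
T=NS,\qquad L=N^{-1/2},\qquad D=\{(\tau,\zeta,Y);\ 0\leq\tau\leq T,\ \zeta\leq L\}.
$$
In \eqref{res} $Y$ is a parameter, and by a solution we mean a continuous function satisfying the equations along the characteristics $d\zeta/d\tau=1/(\omega_jP_j)$. These speeds are positive, so backward characteristics from $D$ stay in $D$.

We will use the following stability. Let $a$ be a solution in $D$ with compact support and $|a|\leq R$. Replace $g$ by a bounded Lipschitz function which differs from it by at most $\eta$ in the ball of radius $R+1$, and change the data at $\tau=0$ by at most $\eta$. If $\eta$ is small, Gronwall's lemma shows that the new solution $\tilde a$ satisfies
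\begin{equation}\label{stab}
|\tilde a-a|\leq C\eta\quad\text{in }D,
\end{equation}
where $C$ depends only on $g$, $R$ and $T$.

\begin{lemma}\label{envelope}
Let $0<\eps<1/3$. There are $c_0,C_0>0$ such that for all large $N$ the system \eqref{res} has a solution $a$ in $D$, with compact support, whose data $a^0$ at $\tau=0$ belong to $C_0^\infty(\{\zeta<L\})$ and satisfy
\begin{gather}
\|a_1^0\|_{L^2}=c_0N^{-1/4},\qquad a_2^0=0,\qquad\|a_3^0\|_{L^2}+\|a_4^0\|_{L^2}\leq C_0N^{1/2},\label{e1}\\
\omega_2\|a_2(T)\|_{L^2(\zeta<L)}>(1-2\eps)\,\omega_1\|a_1^0\|_{L^2}.\label{e2}
\end{gather}
\end{lemma}
\begin{proof}
We first solve in the strip $0\leq\zeta\leq L$. In the variables $\sigma=\tau/N\in[0,S]$ and $y=\zeta/L\in[0,1]$ the system is
\begin{align*}
(\pa_\sigma+\epsilon_j\pa_y)a_j&=\frac{iN}{2\omega_j}\,g_j(a),&\epsilon_j&=\frac{N^{3/2}}{\omega_jP_j}=O(N^{-1/2}),&j&=1,2,\\
(\pa_y+\epsilon_j\pa_\sigma)a_j&=\frac{iP_j}{2N^{1/2}}\,g_j(a),&\epsilon_j&=\frac{\omega_jP_j}{N^{3/2}}=O(N^{-3/2}),&j&=3,4.
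\end{align*}
Choose $\chi\in C_0^\infty((0,1)\times\R^{d-1})$ with $0\leq\chi\leq1$ and $|\{\chi=1\}|\geq(1-\eps)\int\chi^2>0$. Choose $\chi_0(Y)\in C_0^\infty$, $0\leq\chi_0\leq1$, equal to $1$ on the support of $\chi$. We impose
$$
a=(\rho\chi,0,0,0)\quad\text{when }\sigma=0,\qquad a=(0,0,\chi_0c(\sigma))\quad\text{when }y=0.
$$
Let $z(\sigma,y,Y)$ solve \eqref{ode} with data $(\rho\chi,0)$ and control $\chi_0c$, and set $a^*=(z,\chi_0c)$. This function is bounded, Lipschitz and independent of $N$. By \eqref{aux} we have $z=0$ where $\chi=0$, so $a^*$ satisfies the boundary conditions.

Replace $g$ by a bounded Lipschitz function which equals it in the ball of radius $\sup|a^*|+1$. The boundary value problem then has a unique solution $a$, by iteration along the characteristics. The equations for $j=3,4$ give $|a_j-a_j^*|\leq CN^{-1/2}$ directly. Since $N/2\omega_1=1+O(N^{-2})$ and $N/2\omega_2=1/n+O(N^{-2})$, the function $a^*$ satisfies the equations for $j=1,2$ up to $O(N^{-1/2})$. Gronwall's lemma in $\sigma$ therefore gives
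$$
\sup|a-a^*|\leq CN^{-1/2},
$$
and for large $N$ the modification of $g$ plays no role. Where $\chi=1$ we get $n|a_2|\geq(1-\eps)\rho-CN^{-1/2}$ at $\sigma=S$. Since $\omega_2/\omega_1\to n$ and $(1-\eps)^{3/2}>1-2\eps$, this proves \eqref{e2}. The first part of \eqref{e1} holds with $c_0=\rho\|\chi\|_{L^2}$.

In the region $\zeta\leq0$ we take $a_1=a_2=0$ and use \eqref{aux}. For $j=3,4$ the characteristic through $(\tau,\zeta)$ reaches $\zeta=0$ at the time $\tau_j=\tau-\omega_jP_j\zeta$, and $|a_j|$ is constant along it. Thus $|a_j|=\chi_0|c_j(\tau_j/N)|$, where $c=(c_3,c_4)$ is extended by zero. This determines the $\Omega_j$, and
$$
a_j=\chi_0\,c_j(\tau_j/N)\exp\Big(-\frac i{2\omega_j}\int_\tau^{\tau_j}\Omega_j\,d\tau'\Big),
$$
with the integral taken along the characteristic, is a continuous solution with compact support. It agrees at $\zeta=0$ with the solution in the strip, and
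$$
\|a_j(0)\|_{L^2}^2=\frac N{\omega_jP_j}\|\chi_0\|_{L^2}^2\|c_j\|_{L^2}^2=O(N).
$$
The data $a_3(0)$, $a_4(0)$ are only continuous. We approximate them uniformly by smooth functions with support in a fixed compact subset of $\{\zeta<L\}$. By \eqref{stab} the solution still exists in $D$, and the strict inequality \eqref{e2} persists.
\end{proof}

Note that the first wave carries energy $\omega_1^2\|a_1^0\|_{L^2}^2\sim N^{3/2}$, while the two controlling waves carry only $O(N)$.

\section{Energies in half spaces and the approximation}
We first record what we need about the Cauchy problem.

\begin{lemma}\label{cauchy}
Suppose that \eqref{range} holds. If $v$ and $w$ solve \eqref{kg} and are bounded in $\cH^1$, then
$$
\|v[t]-w[t]\|_{1/2}\leq Ce^{C|t|}\|v[0]-w[0]\|_{1/2},
$$
where $C$ depends on the bound. If $v[0]\in\cH^s$ and $1<s\leq3/2$, then $v[t]\in\cH^s$ for all $t$.
\end{lemma}
\begin{proof}
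If $d=1$ the solutions are bounded and we use the energy inequality in $\cH^{1/2}$. If $d\geq2$, let $q=2(d+1)/(d-1)$. On a time interval $I$ of length at most $1$, Strichartz's estimate \cite{St,GV} bounds the $L^\infty\cH^{1/2}$ and $L^q_{t,x}$ norms of a solution of the linear equation by the $\cH^{1/2}$ norm of the data and the $L^1H^{-1/2}+L^{q'}_{t,x}$ norm of the source. We have $v-w\in L^q_{t,x}$ by Sobolev's lemma, and
$$
|f(v)-f(w)|\leq C(1+V)|v-w|,\qquad V=(|v|+|w|)^{4/(d+1)}.
$$
Since $1/q'-1/q=2/(d+1)$ and $\|V\|_{L^{(d+1)/2}(I\times\R^d)}\leq C|I|^{2/(d+1)}$, the estimate follows on short intervals, and then by iteration. For the last statement take $w$ to be a translate of $v$, and use the characterization of $\cH^s$ by first differences in $\cH^{1/2}$.
\end{proof}

Let $f_\nu$ be the odd function with $f_\nu'=\min(f',\nu)$, and $F_\nu$ its primitive vanishing at $0$. The solutions $v_\nu$ with this Lipschitz nonlinearity and the data of $v$ are bounded in $\cH^1$. Any weak limit as $\nu\to\infty$ solves \eqref{kg}, and so equals $v$ by the lemma. Hence local energy inequalities may be derived for $v_\nu$ and then passed to the limit. In particular supports spread at most with speed one, and a sum of solutions is a solution as long as their supports are disjoint.

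We now fix $N$ and the solution $a$ of Lemma \ref{envelope}; constants may depend on them. With the notation \eqref{slow}, an amplitude $b(\zeta,Y)\in\C^4$ defines Cauchy data at time $t$ by
$$
\cW[b](t)=\delta\sum_{j=1}^42\re\big(b_j(\zeta,Y)e^{i\varphi_j}\,(1,i\omega_j)\big).
$$
Let $t_*=T/\mu$. At time $t$ the region $D$ is the half space $\Sigma_t=\{x_1\geq t-L/\mu\}$, whose boundary moves inward with speed one.

\begin{lemma}\label{approx}
There is a constant $C_1$ with the following property. For every small $\eta>0$ there is a smooth $\tilde a$ with compact support in $(\zeta,Y)$, such that $\tilde a(0)=a^0$ and $|\tilde a-a|\leq C_1\eta$ in $D$. If $\delta<\delta(\eta)$ there is a smooth real function $U$ such that for $0\leq t\leq t_*$
\begin{gather}
\|U[t]-\cW[\tilde a(\mu t)](t)\|_1\leq C_\eta\,\mu A,\label{u1}\\
\|U(t)\|_{L^\infty(\Sigma_t)}\leq C_1\delta,\qquad\|\square U+U+f(U)\|_{L^2(\Sigma_t)}\leq C_1\eta\,\mu A.\label{u2}
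\end{gather}
The same holds with $\varphi$ replaced by $\varphi+\theta$, uniformly in $\theta\in\T^3$.
\end{lemma}
\begin{proof}
Let $R=\sup|a|$. Choose $\tilde g\in C_0^\infty$ with $\tilde g(0)=0$ and $|\tilde g-g|\leq\eta$ in the ball of radius $R+1$. Let $\tilde a$ solve \eqref{res} with $\tilde g$ in place of $g$ and with data $a^0$. It is smooth, its support for $0\leq\tau\leq T$ lies in a compact set independent of $\eta$, and \eqref{stab} holds.

The continuous function $f(W(b,\theta))-W(g(b),\theta)$ vanishes when $b=0$. By \eqref{g} its Fourier coefficients at the forms $\pm\theta_j$ are zero. We take a Fej\'er mean in $\theta$ and then smooth the finitely many coefficients in $b$. This approximates the function within $\eta$, for $|b|\leq R+1$, by a real finite sum
$$
q(b,\theta)=\sum q_m(b)e^{im\cdot\theta},\qquad q_m\in C^\infty,\quad q_m(0)=0,
$$
in which $D_m\neq0$ by Lemma \ref{match}. Set
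$$
U=\delta W(\tilde a,\varphi)-\delta\mu\sum D_m^{-1}q_m(\tilde a)e^{im\cdot\varphi}.
$$
Then \eqref{u1} and the first part of \eqref{u2} are clear. Since $\omega_j-k_j=P_j^{-1}$,
$$
(\square+1)(\tilde a_je^{i\varphi_j})=\big(2i\mu(\omega_j\pa_\tau+P_j^{-1}\pa_\zeta)\tilde a_j+O_\eta(\mu^2+\ell^{-2})\big)e^{i\varphi_j}.
$$
Using also $\delta^p=\delta\mu$ and $\ell^{-2}=o(\mu)$, we find that as $\delta\to0$
$$
\square U+U+f(U)=\delta\mu\big(f(W(\tilde a,\varphi))-W(\tilde g(\tilde a),\varphi)-q(\tilde a,\varphi)+o(1)\big).
$$
In $\Sigma_t$ this is $O(\eta\delta\mu)$ for small $\delta$. It is supported in a set of volume $O(\mu^{-1}\ell^{d-1})$, which proves \eqref{u2}.
\end{proof}

\begin{lemma}\label{error}
Let $v$ be the solution of \eqref{kg} with $v[0]=\cW[a^0](0)$. There is a constant $C_2$ such that if $\eta$ is small and $\delta<\delta(\eta)$, then
\begin{equation}\label{err}
\|v[t]-U[t]\|_{\cH^1(\Sigma_t)}\leq C_2\eta A,\qquad0\leq t\leq t_*.
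\end{equation}
\end{lemma}
\begin{proof}[Proof when $p\leq2$]
Let $r=v_\nu-U$, with $\nu$ so large that $f_\nu(U)=f(U)$. Then
$$
\square r+r+f_\nu(r)=-\big(\square U+U+f(U)\big)-\big(f_\nu(U+r)-f_\nu(U)-f_\nu(r)\big).
$$
Since $p-1\leq1$ we have $|f_\nu'(U+u)-f_\nu'(u)|\leq p|U|^{p-1}$ for all $u$. Integrating in $u$ from $0$ to $r$ shows that the last bracket is at most $C\mu|r|$ in $\Sigma_t$. Let
$$
e(t)^2=\int_{\Sigma_t}r_t^2+|\nabla r|^2+r^2+2F_\nu(r)\,dx.
$$
The energy flux through the boundary has a favorable sign, since $F_\nu\geq0$. Hence by \eqref{u2}
\begin{equation}\label{gron}
e(t)\leq e(0)+C\mu\int_0^t\big(\eta A+e(t')\big)\,dt'.
\end{equation}
By \eqref{u1} and Sobolev's lemma, $e(0)=o(A)$. Since $\mu t_*=T$, Gronwall's lemma gives $e(t)\leq C_2\eta A$. Now let $\nu\to\infty$.
\end{proof}

\begin{proof}[Proof when $p>2$]
In this case $d\leq2$ by \eqref{range}, and we need a pointwise bound on $v$. For $\vartheta=(\vartheta_1,\vartheta_4)\in\T^2$ let $v^\vartheta$ and $U^\vartheta$ be obtained by replacing $\varphi$ with $\varphi+(\vartheta_1,0,\vartheta_4)$ in the data and in Lemma \ref{approx}. Assume that on some interval $[0,t_1]\subset[0,t_*]$
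\begin{equation}\label{boot}
|v^\vartheta|\leq(C_1+2)\delta\quad\text{in }\Sigma_t,\qquad\text{for all }\vartheta.
\end{equation}
Then $|f(v^\vartheta)-f(U^\vartheta)|\leq C\mu|v^\vartheta-U^\vartheta|$ there. Hence \eqref{gron} holds for the linear energy of $v^\vartheta-U^\vartheta$, and \eqref{err} holds for all $\vartheta$ on this interval. We will show that $C_1+2$ can be replaced by $C_1+1$. The lemma then follows by continuity.

Let $k=(k_1,k_4)$, and define $w(t,X,Y,\vartheta)$ by
$$
v^\vartheta(t,x)=\delta\,w(t,\mu x_1,x'/\ell,\vartheta-kx_1).
$$
Define $\bar w$ from $U^\vartheta$ in the same way. Then
$$
w_{tt}-Z^2w-\ell^{-2}\triangle_Yw+w+\mu f(w)=0,\qquad Z=\mu\pa_X-k\cdot\pa_\vartheta.
$$
Since $k_3=0$, the data of $w$ are smooth, compactly supported and independent of $\delta$ and $\eta$. The map $f:H^1\to L^2$ is $C^2$, because $p>2$ and $d\leq2$. So the flow of \eqref{kg} is $C^2$ on $\cH^1$, and we may differentiate the equation twice in $(X,Y,\vartheta)$. Let $Q_t=\{X\geq\mu t-L\}\times\R^{d-1}\times\T^2$ and
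$$
e_2(t)^2=\|w_t\|^2_{H^2(Q_t)}+\|Zw\|^2_{H^2(Q_t)}+\ell^{-2}\|\nabla_Yw\|^2_{H^2(Q_t)}+\|w\|^2_{H^2(Q_t)}.
$$
By \eqref{boot} and the interpolation inequality $\|\nabla w\|_{L^4}^2\leq C\|w\|_{L^\infty}\|w\|_{H^2}$ we have $\|f(w)\|_{H^2(Q_t)}\leq Ce_2$. The energy inequality in $Q_t$ gives $e_2'\leq C\mu e_2$. Hence $e_2\leq C$, with a constant independent of $\delta$, $\eta$ and $t_1$.

Fix a point of $Q_t$. Use as coordinates the parameter $\beta\in[0,1/k_1]$ along the lines of $Z$, and the variables $(X,Y,\vartheta_4)$ on the slice $\vartheta_1=\text{const}$ through the point. These lines stay in $Q_t$, and the Jacobian is $k_1$. The bound on $e_2$ says that $w$ is bounded in $H^1_\beta(H^2)$, where $H^2$ is taken in $d+1\leq3$ variables. By Sobolev's lemma $w$ is H\"older continuous of order $1/2$ in these coordinates, uniformly. If $|w|>C_1+1$ at the point, it follows that $|w-\bar w|\geq1/2$ on a subset of $Q_t$ whose measure has a fixed positive lower bound. But by \eqref{err}
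$$
\|w-\bar w\|^2_{L^2(Q_t)}=A^{-2}\int_{\T^2}\|v^\vartheta-U^\vartheta\|^2_{L^2(\Sigma_t)}\,d\vartheta\leq C\eta^2,
$$
which is a contradiction for small $\eta$.
\end{proof}

\section{The incompleteness}
For a fixed $b\in C_0^\infty$, the Fourier transform of the $j$th term in $\cW[b](t)$ concentrates at $\xi=(\pm k_j,0)$ as $\delta\to0$, with rapidly decreasing tails. Since the $|k_j|$ are distinct, we have for $s\geq1$, uniformly in $t$,
\begin{equation}\label{packet}
\langle\cW[b],\cW[b']\rangle_s=4A^2\Big(\sum_j\omega_j^{2s}\re\int b_j\overline{b_j'}\,d\zeta\,dY+o(1)\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{transfer}]
We may assume that $\eps<1/3$, and it suffices to prove \eqref{t2} with $3\eps$ in place of $\eps$. Choose an odd $n>2\Lambda$, then the control of Lemma \ref{steer}, and then $N$. We take $N$ so large that Lemma \ref{envelope} holds, that $k_2>\Lambda N$, and that
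$$
\sum_j\omega_j^2\|a_j^0\|_{L^2}^2<(1+\eps)^2\omega_1^2\|a_1^0\|_{L^2}^2,
$$
which is possible by \eqref{e1}. Let $v$ be as in Lemma \ref{error}. By \eqref{packet}, for small $\delta$,
\begin{equation}\label{size}
A\omega_1\|a_1^0\|_{L^2}<\|v[0]\|_1<2(1+\eps)A\omega_1\|a_1^0\|_{L^2}.
\end{equation}
The data contain only the waves $1$, $3$, $4$, for which $\omega_j<N$, and $\int F(v(0))\,dx=O(\mu A^2)$. This gives \eqref{t1} and the first part of \eqref{t2} for small $\delta$. In particular $\|v[t_*]\|_1=O(A)$.

By \eqref{e2} there is an $h\in C_0^\infty(\{\zeta<L\})$ with $\|h\|_{L^2}=1$ and
$$
\omega_2\re\int a_2(T)\bar h\,d\zeta\,dY>(1-2\eps)\,\omega_1\|a_1^0\|_{L^2}.
$$
Let $\Phi=\cW[(0,h,0,0)](t_*)$. It is supported in $\Sigma_{t_*}$, and
$$
\|\Phi\|_1=A(2\omega_2+o(1)),\qquad\|\Pi_{\leq\Lambda N}\Phi\|_1=o(A).
$$
The inner product of $\cH^1$ is local, so \eqref{err}, \eqref{u1} and \eqref{packet} give
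$$
\langle v[t_*],\Phi\rangle_1\geq4A^2\Big(\omega_2^2\re\int a_2(T)\bar h\,d\zeta\,dY-C\eta-o(1)\Big).
$$
We fix $\eta$ small and then take $\delta$ small. By the Cauchy-Schwarz inequality and \eqref{size},
$$
\|\Pi_{>\Lambda N}v[t_*]\|_1>2(1-2\eps)A\omega_1\|a_1^0\|_{L^2}>(1-3\eps)\|v[0]\|_1.
$$

It remains to adjust the size. As $\delta\to0$ we have $t_*\to\infty$ and, by \eqref{range}, $A\to0$. We may therefore assume that $t_*>\Lambda$ and $\|v[0]\|_1<\lambda$. Choose an integer $J$ with $\lambda<J^{1/2}\|v[0]\|_1<2\lambda$, and add $J$ translates of $v$. If they are far apart, the sum solves \eqref{kg} for $0\leq t\leq t_*$, and its energy is $JE(v)$. As the mutual distances tend to infinity, the square of each norm in \eqref{t1} and \eqref{t2} tends to $J$ times its value for $v$, by the Riemann-Lebesgue lemma. The strict inequalities therefore persist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
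For an integer $M\geq1$ let $\mathcal O_M$ be the set of data in $\cH^s$ for which $\|v[t]\|_s>M$ at some time $t>M$. The $\cH^s$ norm is lower semicontinuous on $\cH^{1/2}$, so $\mathcal O_M$ is open by Lemma \ref{cauchy}.

To see that it is dense, let $w$ be a solution with $C_0^\infty$ data and let $\eta>0$. Choose $\Lambda>M$ with $\Lambda^{s-1}\eta>4M$. Apply Theorem \ref{transfer} with $\eps=1/2$ and $\lambda=\eta N^{1-s}/2$. This gives a solution $v$ with
$$
\|v[0]\|_s<\eta,\qquad\|v[t_*]\|_s\geq\tfrac12(\Lambda N)^{s-1}\lambda=\tfrac14\Lambda^{s-1}\eta>M.
$$
Fix $R$ with $\|\Pi_{\leq R}v[t_*]\|_s>M$. For large $|x_0|$ the function $u=w+v(\cdot,\cdot-x_0)$ solves \eqref{kg} for $0\leq t\leq t_*$, and as $|x_0|\to\infty$
$$
\|\Pi_{\leq R}u[t_*]\|_s^2\to\|\Pi_{\leq R}w[t_*]\|_s^2+\|\Pi_{\leq R}v[t_*]\|_s^2>M^2.
$$
Hence $u[0]\in\mathcal O_M$ for large $|x_0|$, and $\|u[0]-w[0]\|_s<\eta$. By Baire's theorem $\bigcap_M\mathcal O_M$ is a dense $G_\delta$.
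\end{proof}

\begin{thebibliography}{CKSTT}
\bibitem[ABDP]{ABDP} J. A. Armstrong, N. Bloembergen, J. Ducuing and P. S. Pershan, \emph{Interactions between light waves in a nonlinear dielectric}, Phys. Rev. 127 (1962), 1918--1939.
\bibitem[CF]{CF} R. Carles and E. Faou, \emph{Energy cascades for NLS on the torus}, Discrete Contin. Dyn. Syst. 32 (2012), 2063--2077.
\bibitem[CG]{CG} R. Carles and I. Gallagher, \emph{Universal dynamics for the defocusing logarithmic Schr\"odinger equation}, Duke Math. J. 167 (2018), 1761--1801.
\bibitem[C]{C} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.
\bibitem[Co]{Co} O. Cohen et al., \emph{Grating-assisted phase matching in extreme nonlinear optics}, Phys. Rev. Lett. 99 (2007), 053902.
\bibitem[CKSTT]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.
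\bibitem[D]{D} J.-M. Delort, \emph{Existence globale et comportement asymptotique pour l'\'equation de Klein-Gordon quasi lin\'eaire \`a donn\'ees petites en dimension 1}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), 1--61; erratum, 39 (2006), 335--345.
\bibitem[GG]{GG} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque 389 (2017).
\bibitem[GV]{GV} J. Ginibre and G. Velo, \emph{The global Cauchy problem for the non linear Klein-Gordon equation}, Math. Z. 189 (1985), 487--505; part II, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989), 15--35.
\bibitem[H]{Ha} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014), 929--964.
\bibitem[HPTV]{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015), e4.
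\bibitem[HN1]{HN1} N. Hayashi and P. I. Naumkin, \emph{Scattering operator for nonlinear Klein-Gordon equations in higher space dimensions}, J. Differential Equations 244 (2008), 188--199.
\bibitem[HN2]{HN2} N. Hayashi and P. I. Naumkin, \emph{Scattering operator for nonlinear Klein-Gordon equations}, Commun. Contemp. Math. 11 (2009), 771--781.
\bibitem[JMR]{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Resonant one dimensional nonlinear geometric optics}, J. Funct. Anal. 114 (1993), 106--231.
\bibitem[KSV]{KSV} R. Killip, B. Stovall and M. Visan, \emph{Scattering for the cubic Klein-Gordon equation in two space dimensions}, Trans. Amer. Math. Soc. 364 (2012), 1571--1631.
\bibitem[LS]{LS} H. Lindblad and A. Soffer, \emph{A remark on asymptotic completeness for the critical nonlinear Klein-Gordon equation}, Lett. Math. Phys. 73 (2005), 249--258.
\bibitem[N]{N} K. Nakanishi, \emph{Energy scattering for nonlinear Klein-Gordon and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal. 169 (1999), 201--225.
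\bibitem[Sa]{Sa} H. Sasaki, \emph{Small data scattering for the three-dimensional nonlinear Klein-Gordon equation with power $5/3<p\leq9/5$}, arXiv:2612.33908.
\bibitem[St]{St} R. S. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. 44 (1977), 705--714.
\end{thebibliography}
\end{document}
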